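\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, natbib}
\usepackage[margin = 1.1in]{geometry}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\real}{\mathbb{R}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scG}{\mathcal{G}}
\newcommand{\scH}{\mathcal{H}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scQ}{\mathcal{Q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\ii}{\mathrm{i}}

\title{Exact Convergence Rates of a Dirichlet Process Mixture of Multivariate Normals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Posterior convergence rates of a Dirichlet process location mixture of normals are determined in every dimension, logarithmic factors included. The Hellinger rate is $n^{-1/2}(\log n)^{(d+1)/2}(\log\log n)^{-d/2}$ over normal mixtures with a compactly supported mixing measure. It is $(\log n/n)^{\beta/(2\beta+d)}$ over compactly supported, locally $\beta$-H\"older densities that satisfy the usual moment conditions. Exact rates are also found under exponential tails, and for twice differentiable densities without moment conditions. Every upper bound is matched by a lower bound for the posterior itself. In particular, the logarithmic gap between this model and the minimax rate cannot be closed.
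\end{abstract}

\section{Introduction}

Dirichlet process (DP) mixtures of normals adapt to the smoothness of a density on $\real^d$ up to powers of $\log n$. Building on the univariate work of \citet{gv01,gv07}, \citet{tokdar11} obtained the posterior rate $n^{-1/2}(\log n)^{(d+1)/2+s}$ at normal mixtures and the rate $n^{-2/(4+d)}(\log n)^{(4d+2)/(d+4)+s}$ at twice differentiable densities, for every $s>0$. \citet{stg13}, extending an approximation of \citet{kruijer10}, covered locally $\beta$-H\"older densities with tails $\exp(-c\|x\|^\tau)$. Their rate is
\begin{equation}\label{old}
\{(\log n)^t/n\}^{\beta/(2\beta+d)},\qquad t>1+d/\tau+d+d/\beta;
\end{equation}
see also \citet[Chapter 9]{gv17}. We know of no better multivariate bounds for these classes, and of no lower bound that separates the posterior rate from the minimax rate.

Logarithmic factors have lately been settled in related frequentist problems. For univariate normal mixtures with a compactly supported mixing measure, \citet{chenwu26} show that the minimax squared Hellinger risk is of order $\log n/(n\log\log n)$. \citet{hm26} give sharp results for maximum likelihood. For DP mixtures of Poisson kernels, \citet{ff26} obtain a squared rate that exceeds the minimax one by a factor $\log n$, and ask whether the posterior does better.

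This article finds the exact rates for the normal kernel. The terms $d+d/\beta$ are removed from \eqref{old}, the rate at normal mixtures is improved, and what remains is shown to be necessary. For compactly supported H\"older densities, and for univariate normal mixtures, the posterior rate with $n$ observations is the minimax rate with $n/\log n$ observations.

Three facts lead to these results. First, a mixture with bandwidth $\sigma$ can reproduce the details of a H\"older density down to the finer scale $\sigma/\sqrt{\log n}$. Second, an accurate mixture needs about one atom per cell of this finer scale, and each atom costs a power of $n$ in prior mass. Third, some normal mixtures lie very close to a mixture with a few atoms and a slightly larger bandwidth, while every substantially better fit has tiny prior mass. At such densities the posterior does not move to the better fit even when the data can detect the difference.

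\section{The DP location mixture model}\label{model}

Write $\phi_\sigma$ for the $N(0,\sigma^2I)$ density on $\real^d$, $p_{F,\sigma}=F*\phi_\sigma$ and $B_a=\{x:\|x\|\le a\}$. The prior $\Pi$ takes $p=p_{F,\sigma}$ with $(F,\sigma^{-d})\sim\textit{DP}(\alpha)\times\textit{Ga}(a_0,b_0)$. Put $|\alpha|=\alpha(\real^d)$ and $\bar\alpha=\alpha/|\alpha|$. We assume that $\bar\alpha$ has a density and that, for some $b>0$,
\begin{equation}\label{base}
d\bar\alpha/dz\ge c\exp(-C\|z\|^b),\qquad \bar\alpha(B_a^c)\le C\exp(-ca^b).
\end{equation}
A normal base measure has $b=2$, the tail exponent used by \citet{tokdar11}.

By \citet{sethuraman94}, $F=\sum_i\pi_i\delta_{Z_i}$ with $\pi_i=V_i\prod_{j<i}(1-V_j)$, where the $V_i\sim\textit{Be}(1,|\alpha|)$ and $Z_i\sim\bar\alpha$ are independent. Since $-\log\sum_{i>H}\pi_i\sim\textit{Ga}(H,|\alpha|)$, we have, as in \citet{tokdar11},
\begin{equation}\label{stick}
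\Pr\Big(\sum_{i>H}\pi_i>w\Big)\le\Big(\frac{e|\alpha|}{H}\log\frac1w\Big)^H,\qquad 0<w<1.
\end{equation}
Also, if $S\sim\textit{Ga}(|\alpha|,1)$ is independent of $F$, then $SF$ is a gamma process \citep{ferguson73}. Its weights and atoms form a Poisson process with intensity $w^{-1}e^{-w}dw\,\alpha(dz)$.

Throughout, $\ell=\log n$ and $n$ is large. The positive constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, may change from line to line. They may depend on the prior and the true density, but not on $n$. A quantity is $O(n^{-\infty})$ if it is $O(n^{-A})$ for every $A$. For a kernel $\psi$ we write $\psi_s=s^{-d}\psi(\cdot/s)$. A hat denotes the Fourier transform and $Z$ a standard normal variable.

\section{Exact posterior convergence rates}

Let $X_1,X_2,\ldots$ be independent with density $p_0$ and law $P_0$. Let $\Pi_n$ be the posterior given the first $n$ of them, and let $h(p,q)=\|\sqrt p-\sqrt q\|_2$. Recall that $\|p-q\|_1\le2h(p,q)$. We consider three kinds of $p_0$.

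\paragraph{Super-smooth densities.} These are the densities $p_{F_0,\sigma_0}$ with $F_0$ compactly supported.

\paragraph{H\"older-smooth densities.} Let $\beta>0$, $0<\tau\le\infty$ and $\nu=\min(\beta,1)/2$. Let $r$ be the least integer strictly larger than $\beta$, and let $\Delta_yf=f(\cdot+y)-f$. A density $p_0$ belongs to $\scH_{\beta,\tau}$ if it meets two conditions. The first is $p_0(x)\le C\exp(-c\|x\|^\tau)$, which for $\tau=\infty$ means that $p_0$ is bounded and compactly supported. The second is that, for some $\eta>0$ and some function $\Lambda\ge1$ with $\int\Lambda^{2\beta+\eta}p_0<\infty$,
\begin{equation}\label{holder}
|\Delta_yp_0(x)|\le p_0(x)\{\Lambda(x)\|y\|\}^\nu,\qquad|\Delta_y^rp_0(x)|\le p_0(x)\{\Lambda(x)\|y\|\}^\beta
\end{equation}
whenever $p_0(x)>0$ and $\|y\|\le1/\Lambda(x)$.

This class contains the densities in Theorem 1 of \citet{stg13}. Indeed, if $L$ is their H\"older envelope, Taylor's theorem gives \eqref{holder} with
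$$\Lambda=C\Big\{1+(L/p_0)^{1/\beta}+\sum_{1\le|k|<\beta}(|D^kp_0|/p_0)^{1/|k|}\Big\},$$
and their moment conditions say that $\int\Lambda^{2\beta+\eta}p_0<\infty$.

\paragraph{Ordinary-smooth densities.} Let $\scO_1$ consist of all compactly supported $C^2$ densities. Let $\scO_2$ consist of those for which also
\begin{equation}\label{integr}
\int_{p_0>0}\|\nabla p_0\|^4/p_0^3<\infty,\qquad\int_{p_0>0}\|\nabla^2p_0\|^2/p_0<\infty.
\end{equation}
The class $\scO_2$ is the one treated in Proposition 3 of \citet{tokdar11}.

\begin{theorem}\label{upper}
For some $M<\infty$, $\Pi_n\{h(p,p_0)>M\epsilon_n\}\to0$ almost surely, where
\begin{enumerate}
\item $\epsilon_n=n^{-1/2}(\log n)^{(d+1)/2}(\log\log n)^{-d/2}$ if $p_0$ is super-smooth;
\item $\epsilon_n=\{(\log n)^t/n\}^{\beta/(2\beta+d)}$ with $t=d/\tau+\max(1,b/\tau)$ if $p_0\in\scH_{\beta,\tau}$;
\item $\epsilon_n=\{(\log n)^{1+d/2}/n\}^{j/(2j+d)}$ if $p_0\in\scO_j$, $j=1,2$.
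\end{enumerate}
\end{theorem}

Call $p_0\in\scH_{\beta,\tau}$ \emph{exact} if it is no smoother, and has no lighter tails, than its indices indicate. Precisely, we require $p_0(x)\ge c\exp(-C\|x\|^\tau)$ when $\tau<\infty$ and, for some $c_0>0$ and all large $\omega$,
\begin{equation}\label{exact}
\|p_0-f\|_1\ge c_0\omega^{-\beta}\quad\mbox{for every $f\in L_1$ with $\hat f$ supported in $B_\omega$.}
\end{equation}
Every $\scH_{\beta,\tau}$ has exact members (Lemma \ref{example}).

\begin{theorem}\label{lower}
None of the rates in Theorem \ref{upper} can be improved. With $\epsilon_n$ as in the corresponding part of that theorem, the following hold.
\begin{enumerate}
\item Fix $a,\sigma_0>0$ and let $p_0=p_{F_0,\sigma_0}$, with $F_0$ ranging over the probability measures on $[-a,a]^d$. For some $m>0$,
$$\inf_{F_0}E_{p_0}\Pi_n\{h(p,p_0)\le m\epsilon_n\}\to0.$$
Moreover, for every $F_0$ in a dense $G_\delta$ set for the weak topology, $\Pi_n\{h(p,p_0)\le m\epsilon_n\}\to0$ almost surely along a subsequence.
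\item For every exact $p_0\in\scH_{\beta,\tau}$ there is an $m>0$ such that, almost surely, $\Pi_n(\|p-p_0\|_1\le m\epsilon_n)\to0$ and the posterior mean is eventually at $L_1$ distance at least $m\epsilon_n$ from $p_0$.
\item For $j=1,2$ and every sequence $\delta_n\to0$, there is a $p_0\in\scO_j$ such that $\Pi_n\{h(p,p_0)\le\delta_n\epsilon_n\}\to0$ almost surely along a subsequence.
\end{enumerate}
\end{theorem}

\begin{remark}
On $\scO_2$ the exponent of $\log n$ drops from $(4d+2)/(d+4)+s$ to $(d+2)/(d+4)$. Theorem 1 of \citet{tokdar11} is stated without \eqref{integr}, although its proof uses that condition. Part 3 shows that without it the Hellinger rate slows to $n^{-1/(2+d)}(\log n)^{1/2}$.
\end{remark}

\begin{remark}
For $\tau\ge b$ we have $t=1+d/\tau$, to be compared with \eqref{old}. For $\tau<b$ the term $b/\tau$ is the price of placing atoms where $\bar\alpha$ is very small. The proof of \eqref{old} uses a polynomial lower bound on the base measure of small cells in a ball of radius $C\ell^{1/\tau}$. Under \eqref{base} that bound requires $\tau\ge b$, and Theorem \ref{lower} shows that the extra term is needed otherwise.
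\end{remark}

Both theorems rest on the next lemma, a version of the argument of \citet{ggv00}. Its use for lower bounds follows \citet{castillo08}. Suppose $n\epsilon_n^2/\ell\to\infty$. Say that $\Pi$ is \emph{$\epsilon_n$-thick} at $p_0$ if there are $\delta>0$, sets $E_n$ and positive functions $q_n$ with
\begin{gather}
P_0(E_n^c)\le n^{-3},\qquad\int_{E_n}p_0(p_0/q_n)^\delta\le1+C\epsilon_n^2,\label{th1}\\
\Pi\{p\ge(1-1/n)q_n\mbox{ on }E_n\}\ge e^{-Cn\epsilon_n^2}.\label{th2}
\end{gather}
Call a sequence of sets $\scA_n$ of pairs $(F,\sigma)$ \emph{negligible} if, almost surely, $\Pi_n(\scA_n)=O(1/n)$.

\begin{lemma}\label{tool}
If $\Pi$ is $\epsilon_n$-thick at $p_0$, there is a constant $C_0$ with the following property. The sets $\scA_n$ are negligible whenever there are tests $\varphi_n\in\{0,1\}$ with
$$\sum_nE_{p_0}\varphi_n<\infty,\qquad\int_{\scA_n}E_p(1-\varphi_n)\,d\Pi\le e^{-C_0n\epsilon_n^2}\quad\mbox{for large }n.$$
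In particular, they are negligible if $\Pi(\scA_n)\le e^{-C_0n\epsilon_n^2}$ for large $n$.
\end{lemma}

\begin{proof}
By \eqref{th1} and Markov's inequality, for a large $C'$, all of $X_1,\ldots,X_n$ lie in $E_n$ and $\prod_i(q_n/p_0)(X_i)\ge e^{-C'n\epsilon_n^2}$, except with probability $n^{-2}+e^{-n\epsilon_n^2}$. So by \eqref{th2} and the Borel--Cantelli lemma, $\int\prod_i(p/p_0)(X_i)\,d\Pi\ge e^{-C_1n\epsilon_n^2}$ eventually, for some $C_1$. Take $C_0=C_1+2$. The variable $(1-\varphi_n)\int_{\scA_n}\prod_i(p/p_0)(X_i)\,d\Pi$ has mean at most $e^{-C_0n\epsilon_n^2}$, so it is eventually below $e^{-(C_1+1)n\epsilon_n^2}$. Finally, $\varphi_n=0$ eventually.
\end{proof}

Sections \ref{s sieve} and \ref{s thick} supply the tests and the thickness. Section \ref{s thin} gives upper bounds on prior mass and finishes the proof of Theorem \ref{upper}. Theorem \ref{lower} is proved in Section \ref{s lower}.

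\section{Sieve construction}\label{s sieve}

\subsection{The stick-breaking sieve}

When $n\epsilon_n^2$ grows like a power of $n$, the sieve of \citet{tokdar11} loses nothing.

\begin{proposition}\label{sieve}
Let $\Pi$ be $\epsilon_n$-thick at $p_0$. If $\epsilon_n\le\bar\epsilon_n\to0$ and $n\bar\epsilon_n^2\ge n^c$, then $\{h(p,p_0)>M\bar\epsilon_n\}$ is negligible for some $M$.
\end{proposition}

\begin{proof}
Take $H=\lceil An\bar\epsilon_n^2/\ell\rceil$ and
$$\scQ=\Big\{p_{F,\sigma}:\max_{i\le H}\|Z_i\|\le n^{1/b},\ \sum_{i>H}\pi_i\le n^{-2},\ n^{-1}\le\sigma\le e^n\Big\}.$$
By \eqref{base} and \eqref{stick}, $\Pi(\scQ^c)\le Ce^{-cn}+(C\ell/H)^H$. Because $\log(H/\ell)\gtrsim\ell$, this is at most $\frac12e^{-C_0n\bar\epsilon_n^2}$ for a large constant $A$. Round $Z_i$ and $\pi_i$, $i\le H$, and $\log\sigma$ to grids of mesh $n^{-3}$. This splits $\scQ$ into $D\le e^{CH\ell}$ sets of $L_1$ diameter $O(n^{-2})$, hence of Hellinger diameter $O(1/n)$.

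If a set is covered by $D$ Hellinger balls of radius $\epsilon/4$, there is a test of $p_0$ against its members at distance above $\epsilon$ with error probabilities at most $De^{-cn\epsilon^2}$ and $e^{-cn\epsilon^2}$, where $c$ is universal \citep[Section 7]{ggv00}. Take $\epsilon=M\bar\epsilon_n$ with $M$ large and apply Lemma \ref{tool}.
\end{proof}

\subsection{A linear sieve}

The super-smooth rate needs tests that pay only for the dimension of an approximating linear space. Related local entropy bounds appear in \citet{chenwu26}, \citet{hm26} and \citet{compton26}.

\begin{proposition}\label{linear}
Let $p_0$ be super-smooth and $0<\underline\sigma\le\sigma_0$. There are $c,C$ such that, if $C\ell^d\le n\epsilon^2\le n$, some test has $E_{p_0}\varphi\le n^{-2}+e^{-cn\epsilon^2}$ and $E_p(1-\varphi)\le e^{-cn\epsilon^2}$ for all $p=p_{F,\sigma}$ with $\sigma\ge\underline\sigma$ and $h(p,p_0)>\epsilon$.
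\end{proposition}

\begin{proof}
Choose $E=B_{C\sqrt\ell}$ with $P_0(E^c)\le n^{-3}$. For $x\in E$ and $\sigma\ge\underline\sigma$, the entire function $\zeta\mapsto p_{F,\sigma}(\zeta x)$ is bounded by $n^C$ on $|\zeta|\le2$. By Cauchy's estimate, a Taylor polynomial of degree $\lceil C'\ell\rceil$ is within $n^{-3}$ of $p_{F,\sigma}$ on $E$. Let $\mathcal V$ be the space of polynomials of at most this degree, multiplied by $1_E$. Its dimension is $D\lesssim\ell^d$.

Put $\scG=\{g:|g|\le1,\int g^2p_0\le\epsilon^2\}$ and $\|f\|_*=\sup_{g\in\scG}\int gf$. This is a norm, bounded by $\|f\|_1$. The unit sphere of $(\mathcal V,\|\cdot\|_*)$ has a $\frac14$-net $\{f_i\}$ of size at most $9^D$. Pick $g_i\in\scG$ with $\int g_if_i\ge\frac34$. Then $\max_i\int g_if\ge\frac12\|f\|_*$ for all $f\in\mathcal V$.

Reject if an observation falls outside $E$, or if $n^{-1}\sum_jg_i(X_j)-\int g_ip_0\ge\epsilon^2/8$ for some $i$. By Bernstein's inequality, $E_{p_0}\varphi\le n^{-2}+9^De^{-cn\epsilon^2}$, which gives the first bound.

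Now take an alternative $p$. If $\int_{E^c}p\ge\epsilon^2/10$, the test accepts with probability at most $e^{-n\epsilon^2/10}$. Otherwise $p-p_0$ is within $\epsilon^2/6$ of $\mathcal V$ in $L_1$. Since $T=\int(p-p_0)^2/(p+p_0)\ge h^2(p,p_0)>\epsilon^2$, the function $\epsilon T^{-1/2}(p-p_0)/(p+p_0)$ lies in $\scG$. Therefore $K=\|p-p_0\|_*\ge\epsilon\sqrt T\ge\epsilon^2$. Some $g_i$ then has
$$\int g_i(p-p_0)\ge\tfrac12(K-\epsilon^2/6)-\epsilon^2/6\ge K/4.$$
Because $g_i^2\in\scG$, we also have $\int g_i^2p\le\epsilon^2+K\le2K$. Bernstein's inequality bounds the probability of acceptance by $e^{-cnK}$.
\end{proof}

\section{Prior thickness}\label{s thick}

We first bound the prior mass near a given mixture. The atom counts come from local moment matching, as in \citet{gv01}, \citet{zhang09} and \citet{mwy24}.

\begin{proposition}\label{mass}
Fix $A,\bar\sigma>0$. Let $F$ be supported in $B_a$, with $1\le a\le n$, and let $1/n\le\sigma\le\bar\sigma$. Then
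$$\Pi(\|p-p_{F,\sigma}\|_\infty\le n^{-A})\ge\exp[-C\{N(\ell+a^b)+\sigma^{-d}\}]$$
in each of the following cases:
\begin{enumerate}
\item $F$ has $N\le n^{3d}$ support points;
\item $N=(\ell+a\sqrt\ell/\sigma)^d$;
\item $a/\sigma\le\ell^{1/4}$ and $N=(\ell/\log\ell)^d$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case 1 write $F=\sum_{i\le N}w_i\delta_{z_i}$ and $v_i=w_i/\sum_{j\ge i}w_j$. Ask that $|V_i-v_i|$ and $\|Z_i-z_i\|$, $i\le N$, and the relative error of the bandwidth all be at most $n^{-A'}$. This event has the stated probability. On it, $\sum_{i\le N}|\pi_i-w_i|+\sum_{i>N}\pi_i\le2N^2n^{-A'}$, since $v_N=1$. The kernel and its first derivatives in location and bandwidth are $O(n^{d+1})$, so a large constant $A'$ suffices.

We reduce the other cases to the first. Suppose $F$ is supported in a ball of radius $R\sigma$. By Carath\'eodory's theorem, some $F'$ with at most $k^d$ atoms, all in the support of $F$, has the same moments of total degree below $k$. By Fourier inversion, directional derivatives of $\phi_\sigma$ of order $k$ are bounded by $\sigma^{-d-k}k^{k/2}$. Taylor's theorem gives
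$$\|p_{F,\sigma}-p_{F',\sigma}\|_\infty\le2\sigma^{-d}(eR/\sqrt k)^k.$$
In case 3 take $R=\ell^{1/4}$ and $k=\lceil C\ell/\log\ell\rceil$. In case 2 apply the bound, with $k=\lceil C\ell\rceil$, to the conditional law of $F$ on each cube of a grid of side $\sigma\sqrt\ell$. For large $C$ the error is below $n^{-A}/2$, and $O(N)$ atoms are used.
\end{proof}

If $q_n=p_{F,\sigma}$ is at least $n^{-C}$ on $E_n$, then Proposition \ref{mass} with $A=C+1$ bounds the probability in \eqref{th2}. It remains to choose $q_n$.

The H\"older case carries the main work. Earlier constructions \citep{kruijer10,stg13} have error $\sigma^\beta$ at bandwidth $\sigma$. We deconvolve with a band-limited kernel, a device also used by \citet{scricciolo14}, but go up to frequencies of order $\sqrt\ell/\sigma$. This amplifies fine details by a small power of $n$. The mixing density still stays positive, because these details are polynomially small. The error becomes $(\sigma/\sqrt\ell)^\beta$.

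From now on, fix an even Schwartz probability density $\chi$ with $\hat\chi$ supported in $B_1$.

\begin{proposition}[H\"older-smooth thickness]\label{thick H}
If $p_0\in\scH_{\beta,\tau}$, then $\Pi$ is $\epsilon_n$-thick at $p_0$, with $\epsilon_n$ as in part 2 of Theorem \ref{upper}.
\end{proposition}

\begin{proof}
Put $s=\epsilon_n^{1/\beta}$, so that $s^{2\beta+d}=\ell^t/n$. Take $E_n=B_a$ with $a=C\ell^{1/\tau}$, so that $P_0(E_n^c)\le n^{-3}$. Choose $\theta,\eta'\in(0,1)$ with $(1-\theta)(2\beta+\eta)=2\beta+\eta'$, and let
$$G=\{x\in E_n:\Lambda(x)\le s^{\theta-1},\ p_0(x)\ge s^{2\beta+1}\}.$$
By Markov's inequality, $P_0(G^c)\lesssim n^{-3}+s^{2\beta+\eta'}+a^ds^{2\beta+1}\lesssim s^{2\beta+\eta'}$. Set
$$R=s^{1-\theta/2},\qquad\kappa=\theta\nu/4,\qquad\lambda=\kappa\log(1/s),\qquad\sigma=s\sqrt\lambda.$$
The first inequality in \eqref{holder} gives
\begin{equation}\label{flat}
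|p_0(x+y)/p_0(x)-1|\le3s^{2\kappa},\qquad x\in G,\ \|y\|\le3R.
\end{equation}

Let $\psi=\sum_{j=1}^r(-1)^{j+1}\binom rj\chi_j$. It has integral one, and
\begin{equation}\label{bias}
p_0*\psi_s(x)-p_0(x)=(-1)^{r+1}\int\chi(y)\,\Delta^r_{sy}p_0(x)\,dy.
\end{equation}
With $\psi^\lambda$ as in Lemma \ref{deconv}, put $g=p_0*\psi_s^\lambda$. Then $g*\phi_\sigma=p_0*\psi_s$, and both $\|\psi^\lambda\|_1$ and $\|g\|_\infty$ are $O(s^{-\kappa})$. The ratios $R/s$ and $R/\sigma$ exceed a positive power of $n$. Hence $|\psi_s^\lambda|$, $\chi_s$ and $\phi_\sigma$ have integrals $O(n^{-\infty})$ outside $B_R$.

By \eqref{flat}, $g(z)=p_0(x)\{1+O(s^\kappa)\}$ whenever $x\in G$ and $\|z-x\|<R$. Thus $0\le g\le2p_0$ on the open $R$-neighborhood $U$ of $G$. Let $f=(g1_U)*\phi_\sigma$. On $G$ we have $f=p_0*\psi_s+O(n^{-\infty})$, so \eqref{holder} and \eqref{bias} give
\begin{equation}\label{relative}
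|f/p_0-1|\lesssim(\Lambda s)^\beta\le s^{\theta\beta}\quad\mbox{on }G.
\end{equation}
Within distance $2R$ of $G$, \eqref{flat} gives $f\le2p_0*\phi_\sigma\le3p_0$. The mass of $f$ farther away is $O(n^{-\infty})$. Therefore $\int_{G^c}f\lesssim s^{2\beta+\eta'}$, and $I=\int f=1+O(s^\beta)$.

Let $F$ give weight $1-1/n$ to the density $g1_U/I$ and weight $1/n$ to the uniform law on $B_{a+1}$. Put $q_n=p_{F,\sigma}$. Then $q_n\ge n^{-2}$ on $E_n$. On $G$ we have $q_n\ge p_0(1+u)$, where $1+u=(1-1/n)f/(Ip_0)$. By \eqref{relative}, $u\to0$ uniformly and $\int_Gp_0u^2\lesssim s^{2\beta}$. Also $\int_Gp_0u\ge-1/n-I^{-1}\int_{G^c}f\ge-Cs^{2\beta}$. Hence
$$\int_{E_n}p_0(p_0/q_n)^\delta\le\int_Gp_0(1-\delta u+Cu^2)+Cn^{2\delta}P_0(G^c)\le1+Cs^{2\beta},$$
provided $\delta$ is so small that $n^{2\delta}s^{\eta'}\le1$. This is \eqref{th1}.

Since $\sigma\asymp s\sqrt\ell$, case 2 of Proposition \ref{mass} applies with $N\asymp\ell^{d/\tau}s^{-d}$. Its exponent is of order $\ell^ts^{-d}=n\epsilon_n^2$, which gives \eqref{th2}.
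\end{proof}

\begin{proposition}[Super-smooth and ordinary-smooth thickness]\label{thick S}
In parts 1 and 3 of Theorem \ref{upper}, $\Pi$ is $\epsilon_n$-thick at $p_0$.
\end{proposition}

\begin{proof}
For a super-smooth $p_0$ take $q_n=p_0$ and $E_n=B_{C\sqrt\ell}$, on which $p_0\ge n^{-C'}$. Then apply case 3 of Proposition \ref{mass}.

For $p_0\in\scO_j$, supported in $B_{a-1}$, take $E_n=B_a$ and $\sigma=\epsilon_n^{1/j}$. Let $F$ give weight $1-\epsilon_n^2$ to $P_0$ and weight $\epsilon_n^2$ to the uniform law on $B_{a+1}$. Then $q_n=p_{F,\sigma}\gtrsim\epsilon_n^2$ on $E_n$. If $j=1$, both $\|q_n-p_0\|_\infty$ and $\int_{E_n^c}q_n$ are $O(\sigma^2)$, so
$$\int p_0^2/q_n-1=\int(p_0-q_n)^2/q_n\lesssim\sigma^2=\epsilon_n^2.$$
If $j=2$, then \eqref{th1} follows from Lemma \ref{renyi}, because $q_n\ge(1-\sigma^4)p_0*\phi_\sigma$. In both cases Proposition \ref{mass} gives an exponent of order $\sigma^{-d}\ell^{1+d/2}=n\epsilon_n^2$.
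\end{proof}

Parts 2 and 3 of Theorem \ref{upper} now follow from Proposition \ref{sieve} with $\bar\epsilon_n=\epsilon_n$.

\section{Prior thinness}\label{s thin}

\subsection{Small bandwidths}

The next result shows that the atom count used above cannot be reduced.

\begin{proposition}\label{thin H}
Suppose $\|\Delta_yp_0\|_1\le C\|y\|^\nu$ for all $y$ and some $\nu\in(0,1)$. Let $0<\tau\le\infty$ and $t=d/\tau+\max(1,b/\tau)$. If $\tau<\infty$, suppose also that $p_0(x)\ge c\exp(-C\|x\|^\tau)$. For each $\theta>0$ there is a $c>0$ such that, for large $n$ and all $\bar\sigma\le n^{-\theta}$,
$$\Pi(\sigma\le\bar\sigma,\ \|p-p_0\|_1\le n^{-\theta})\le\exp(-c\,\bar\sigma^{-d}\ell^{d/2+t}).$$
\end{proposition}

The first hypothesis clearly holds on $\scO_1$. It holds on $\scH_{\beta,\tau}$ because $\|\Delta_yp_0\|_1=2\int(-\Delta_yp_0)_+\le2\|y\|^\nu\int\Lambda^\nu p_0$.

\begin{proof}
Let $\varrho$ be the density proportional to $(1+\|y\|)^{-d-1}$ and let $\psi=\chi*\varrho$. Then $\psi\asymp\varrho$. So there is a constant $R\ge1$ such that, for every $s>0$,
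\begin{equation}\label{twoscale}
\psi_s(y)\le\tfrac12\psi_{Rs}(y),\qquad\|y\|\ge Rs.
\end{equation}
Put $\kappa=\theta\nu/4$ and $s=\bar\sigma/\sqrt{\kappa\ell}$. Take $(F,\sigma)$ in the event under study, $u\in\{s,Rs\}$ and $\lambda=\sigma^2/u^2\le\kappa\ell$. By Lemma \ref{deconv}, the kernel $\psi^\lambda=\chi^\lambda*\varrho$ has integral one, $\int|\psi^\lambda(y)|(1+\|y\|^\nu)\,dy\lesssim n^\kappa$, and $F*\psi_u=p_{F,\sigma}*\psi_u^\lambda$. Hence
\begin{equation}\label{recover}
\|F*\psi_u-p_0\|_1\le Cn^\kappa(n^{-\theta}+u^\nu)\le n^{-2\kappa}.
\end{equation}

Fix $H$ and suppose $\sum_{i>H}\pi_i\le n^{-2\kappa}$. Let $W$ be the set of points at distance at least $Rs$ from each of $Z_1,\ldots,Z_H$. By \eqref{twoscale},
$$\int_WF*\psi_s\le\frac12\int_WF*\psi_{Rs}+n^{-2\kappa}.$$
With \eqref{recover} this gives $P_0(W)\le5n^{-2\kappa}$.

There is a set $T$ of volume $\asymp\ell^{d/\tau}$ on which $p_0\ge n^{-\kappa}$. For $\tau=\infty$ take a fixed set $\{p_0\ge c\}$ of positive volume. Otherwise take $T=B_{2a}\setminus B_a$ with $a=c\ell^{1/\tau}$. The volume of $T\cap W$ is at most $5n^{-\kappa}$, so the balls of radius $Rs$ around $Z_1,\ldots,Z_H$ cover half of $T$. Thus more than $N$ of these atoms lie within $Rs$ of $T$, for a non-random integer $N\asymp\bar\sigma^{-d}\ell^{d/2+d/\tau}$ that does not depend on $H$.

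With $H=N$ this is impossible, so the event forces $\sum_{i>N}\pi_i>n^{-2\kappa}$. By \eqref{stick} and $N\ge n^\theta$, its probability is at most $(C\ell/N)^N\le e^{-cN\ell}$. This settles the case $\tau\ge b$. For $\tau<b$ take $H=\lceil N\ell^{b/\tau}\rceil$. By \eqref{base} and \eqref{stick}, the probability is at most
$$(C\ell/H)^H+\binom HN\bar\alpha(B_{a/2}^c)^N\le e^{-H}+\{C\ell^{b/\tau}\exp(-c\ell^{b/\tau})\}^N\le\exp(-c'N\ell^{b/\tau}).\qedhere$$
\end{proof}

\subsection{Bandwidths below that of a given mixture}

\citet{mwy24} bound the number of components of an accurate mixture from below through the least eigenvalue of a trigonometric moment matrix. Counting components is not enough here, because for so few atoms \eqref{stick} charges only $O(\log\ell)$ each. Instead we turn the eigenvalue bound into an anti-concentration bound for the moments of a DP.

\begin{proposition}\label{thin S}
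Fix $\bar\sigma$ and a probability measure $G$. For $\sigma_1\le\bar\sigma$ let
$$\scA=\{(F,\sigma):\sigma^2\le\sigma_1^2-v,\ \|p_{F,\sigma}-p_{G,\sigma_1}\|_1\le n^{-1/3}\}.$$
The following hold for large $n$, uniformly in $\sigma_1$.
\begin{enumerate}
\item If $v\in(0,1]$ is fixed, then $\Pi(\scA)\le\exp(-c\ell^{d+1})$.
\item If the support of $G$ is $Y^d$ for a set $Y$ of $J$ real numbers, and $v=\ell^{-24J}$, then $\Pi(\scA)\le\exp\{-c_*\ell^{d+1}/(\log\ell)^d\}$, where $c_*>0$ depends only on $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\sigma$ with $\sigma^2\le\sigma_1^2-v$, and let $\scA_\sigma$ be the corresponding section of $\scA$. Then $p_{G,\sigma_1}=p_{G',\sigma}$ with $G'=G*N(0,(\sigma_1^2-\sigma^2)I)$. Take $k=\lfloor c_1\ell\rfloor$ in case 1 and $k=\lfloor c_1\ell/\log\ell\rfloor$ in case 2, with $c_1$ small. Let $\mathbf e(z)$ be the vector of the $N=(2k+1)^d$ tensor products of
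$$1,\qquad\sqrt2\cos(jz_i/\sqrt k),\qquad\sqrt2\sin(jz_i/\sqrt k),\qquad1\le j\le k.$$
Then $\|\mathbf e(z)\|^2=N$. Put $\bM(F)=\int\mathbf e\mathbf e^T\,dF$. One of its columns is $\int\mathbf e\,dF$.

Translating a measure conjugates $\bM$ by an orthogonal matrix. So a lower bound on the least eigenvalue survives convolution with any probability measure. The matrix of a product measure is a Kronecker product. Hence, by Lemma \ref{trig}, the least eigenvalue of $\bM(G')$ is at least $e^{-Ckd}$ in case 1 and at least $\ell^{-76kd}\min_{y\in Y^d}G\{y\}$ in case 2. For small $c_1$ both exceed $2n^{-1/24}$, and in case 2 this choice of $c_1$ depends only on $d$.

Let $F\in\scA_\sigma$. Then $|\hat F(\xi)-\hat G'(\xi)|\le n^{-1/3}e^{\bar\sigma^2\|\xi\|^2/2}$, and the entries of $\bM$ involve only frequencies with $\|\xi\|^2\le4dk$. So the entries of $\bM(F)-\bM(G')$ are at most $2^dn^{-1/3}e^{2d\bar\sigma^2k}\le n^{-1/4}$ in absolute value, after reducing $c_1$ in case 1. In particular $\det\bM(F)\ge n^{-N/24}$.

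Consider the gamma process $\Gamma=SF$. If $F\in\scA_\sigma$ and $1\le S\le1+n^{-1/4}$, then $\det\bM(\Gamma)\ge n^{-N/24}$, and $\int\mathbf e\,d\Gamma$ lies in a fixed cube $Q\subset\real^N$ of side $Cn^{-1/4}$. Therefore
\begin{equation}\label{det1}
cn^{-1/4}n^{-N/24}\Pr(F\in\scA_\sigma)\le E\Big[1\Big\{\int\mathbf e\,d\Gamma\in Q\Big\}\det\bM(\Gamma)\Big].
\end{equation}
Let $\mathbf V(z)$ be the matrix with columns $\mathbf e(z_1),\ldots,\mathbf e(z_N)$. By the Cauchy--Binet formula, $N!\det\bM(\Gamma)$ is the sum of $w_1\cdots w_N\{\det\mathbf V(z)\}^2$ over ordered $N$-tuples of distinct points $(w_i,z_i)$ of the Poisson process. The multivariate Mecke formula \citep[Theorem 4.4]{lp17} computes the mean of such a sum by integrating the $N$ points against the intensity and adding them to the process. The factors $w_i$ cancel, and the right side of \eqref{det1} equals
$$\frac1{N!}\int\{\det\mathbf V(z)\}^2\,E\int_{\real_+^N}1\Big\{\int\mathbf e\,d\Gamma+\mathbf V(z)w\in Q\Big\}e^{-\sum_iw_i}\,dw\ \alpha^N(dz).$$
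The inner integral is at most $\mathrm{vol}(Q)/|\det\mathbf V(z)|$, and $|\det\mathbf V(z)|\le N^{N/2}$ by Hadamard's inequality. So the display is at most $C^Nn^{-N/4}$. It follows that
$$\Pr(F\in\scA_\sigma)\le C^Nn^{1/4-5N/24}\le n^{-N/6}.$$
Integrating over $\sigma$ proves both assertions.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{upper}]
By Propositions \ref{thick S} and \ref{sieve}, with $\bar\epsilon_n=n^{-2/5}$, the set $\{\|p-p_0\|_1>n^{-1/3}\}$ is negligible. Let $v=\min(1,\sigma_0^2/2)$. Since $n\epsilon_n^2=o(\ell^{d+1})$, case 1 of Proposition \ref{thin S} and Lemma \ref{tool} then show that $\{\sigma^2\le\sigma_0^2-v\}$ is negligible. For the remaining bandwidths apply Proposition \ref{linear} with $\epsilon=M\epsilon_n$ and $M$ large, and Lemma \ref{tool} again.
\end{proof}

\section{Sharpness of the rates}\label{s lower}

We prove the three parts of Theorem \ref{lower}, leaving the first and hardest to the end.

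\subsection{H\"older-smooth densities}

Define $\omega$ by $c_0\omega^{-\beta}=2m\epsilon_n$ and put $\bar\sigma=4\sqrt\ell/\omega$. By Lemma \ref{deconv} and \eqref{exact}, every density of the form $p_{F,\bar\sigma}$ is at $L_1$ distance at least $2m\epsilon_n-C/n$ from $p_0$. Every $p_{F,\sigma}$ with $\sigma>\bar\sigma$ has this form, and so does every average of such densities. Both claims of part 2 therefore follow if $\{\sigma\le\bar\sigma\}$ is negligible.

Fix $0<\theta<\min(1,\beta)/(2\beta+d)$. The set $\{\|p-p_0\|_1>n^{-\theta}\}$ is negligible by Propositions \ref{sieve} and \ref{thick H}. By Proposition \ref{thin H}, the rest of $\{\sigma\le\bar\sigma\}$ has prior mass at most $\exp(-cm^{-d/\beta}n\epsilon_n^2)$, with $c$ free of $m$. Lemma \ref{tool} applies when $m$ is small. \qed

\subsection{Ordinary-smooth densities}

Let $w_0,w_1,\ldots$ be translated and dilated copies of $\exp\{-1/(1-\|x\|^2)\}1\{\|x\|<1\}$, supported on disjoint balls inside a bounded set. For $s_i\in(0,1)$ take
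$$p_0(x)\propto w_0(x)+\sum_{i\ge1}\kappa_is_i^{2j}w_i(x)\{2+\cos(x_1/s_i)\}.$$
The $C^2$ norm of the $i$th term is at most $C_i\kappa_i$, with $C_i$ free of $s_i$. When $j=2$, the same is true of its contribution to \eqref{integr}. Take $\kappa_i=2^{-i}/C_i$. Then $p_0\in\scO_j$, and the normalizing constant stays between two positive bounds, whatever the $s_i$.

We claim that there is a $c_i>0$ such that, if $s_i$ is small enough in terms of $i$,
\begin{equation}\label{bumps}
\sigma\ge10s_i\quad\mbox{implies}\quad h(p_{F,\sigma},p_0)\ge c_is_i^j.
\end{equation}
Let $y=(\pi s_i,0,\ldots,0)$. By the Cauchy--Schwarz inequality, $p=p_{F,\sigma}$ satisfies
$$p(x+y)p(x-y)\ge e^{-\|y\|^2/\sigma^2}p(x)^2\ge0.9\,p(x)^2.$$
Let $x$ lie in the ball concentric with the $i$th ball and of half its radius, with $\cos(x_1/s_i)\ge\frac12$. Then $p_0(x+y)p_0(x-y)\le0.4\,p_0(x)^2$ for small $s_i$. So $p/p_0\notin[0.9,1.1]$ at one of $x,x+y,x-y$. At that point $(\sqrt p-\sqrt{p_0})^2\ge c_i's_i^{2j}$. Integrating over these $x$ proves \eqref{bumps}.

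Choose an increasing sequence $n_i$ with $\delta_{n_i}<c_i/i^j$, and so large that $s_i=\epsilon_{n_i}^{1/j}/i$ is small enough for \eqref{bumps}. For $n=n_i$, the inequality $h(p,p_0)\le\delta_n\epsilon_n$ forces $\sigma<10s_i$. Proposition \ref{thin H}, with $\tau=\infty$ and $\theta<1/(2j+d)$, bounds its prior probability by $\exp(-ci^dn\epsilon_n^2)$ for large $i$. Lemma \ref{tool} gives part 3. \qed

\subsection{Super-smooth densities}

Put $\zeta=\sqrt{c_*}\,\epsilon_n/2$ and $m=\sqrt{c_*}/40$, with $c_*$ from Proposition \ref{thin S}. Define
$$\Psi_n(F_0)=E_{p_{F_0,\sigma_0}}\Pi_n\{h(p,p_{F_0,\sigma_0})\le m\epsilon_n\}.$$

\begin{proposition}\label{trap}
Let $G$ have support $Y^d$ for a finite $Y\subset(-a,a)$. There are probability measures $F_n$ on $[-a,a]^d$ with $F_n\to G$ weakly and $\Psi_n(F_n)\to0$.
\end{proposition}

\begin{proof}
Let $J$ be the size of $Y$, and put
$$v=\ell^{-24J},\qquad\sigma_1^2=\sigma_0^2+\ell^{-2},\qquad\sigma_2^2=\sigma_1^2-v,\qquad p_*=p_{G,\sigma_1}.$$
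We perturb $p_*$ in a direction that no mixture with $\sigma\ge\sigma_2$ can follow.

\emph{Step 1: the direction.} Let $D=2J\lfloor\ell/(20J\log\ell)\rfloor$, so that $\ell^D=n^{1/10+o(1)}$. Put
$$Q(z)=\prod_{y\in Y}(z-y)^{D/J},\qquad q(x)=E\,Q(x_1+\ii\sigma_2Z).$$
Then $Q\ge0$ on $\real$, and $q$ is a real monic polynomial of degree $D$ in $x_1$. Recall that $Ef(x+c(Z'+\ii Z))=f(x)$ for a polynomial $f$ and independent standard normal $Z,Z'$. So for $\sigma\ge\sigma_2$,
$$q*\phi_\sigma(z)=E\,Q\big(z_1+(\sigma^2-\sigma_2^2)^{1/2}Z\big)\ge0.$$
In particular $\mu=\int qp_*$ satisfies $0\le\mu\le v^{D/(2J)}E(2a+|Z|)^D\le\ell^{-11D}\le1/n$. Expansion in Hermite polynomials gives $\|q-\mu\|_{L_2(p_*)}\ge\sigma_1^D\sqrt{D!}\ge1$. Hence $u=(q-\mu)/\|q-\mu\|_{L_2(p_*)}$ satisfies
\begin{equation}\label{u}
\int up_*=0,\qquad\int u^2p_*=1,\qquad u*\phi_\sigma\ge-1/n\ \mbox{ for }\sigma\ge\sigma_2.
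\end{equation}
By Minkowski's inequality, $|u(x)|\le(\|x\|+\sqrt\ell)^D$ for all $x\in\mathbb C^d$.

\emph{Step 2: the true density.} Let $\rho=\ell^{-2}/\sigma_1^2$ and let $\mathbf Z\sim N(0,I)$. For $y\in Y^d$ define the real polynomial
$$u_y(z)=E\,u\big(y+(z-y+\ii\sqrt\rho\,\sigma_0\mathbf Z)/\rho\big).$$
It is bounded in absolute value by $\{C\ell^2(1+\|z-y\|)\}^D$. If $z\sim N(y,\ell^{-2}I)$ and $x\mid z\sim N(z,\sigma_0^2I)$, then $z-y\mid x\sim N(\rho(x-y),\rho\sigma_0^2I)$. So $E\{u_y(z)\mid x\}=u(x)$. Consequently the function
$$\sum_{y\in Y^d}G\{y\}\,\phi_{1/\ell}(z-y)\{1-\zeta u_y(z)\}$$
has convolution with $\phi_{\sigma_0}$ equal to $p_*(1-\zeta u)$, and has integral one.

Restrict each summand to $\|z-y\|\le\ell^{-1/4}$. This removes total variation $O(n^{-\infty})$. What remains is nonnegative, since there $\zeta|u_y|\le n^{-1/2+1/5+o(1)}$. Let $F_n$ be its normalization and $p_n=p_{F_n,\sigma_0}$. Then $F_n$ is supported in $[-a,a]^d$, $F_n\to G$, and
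\begin{equation}\label{pn}
p_n=p_*(1-\zeta u)+O(n^{-\infty})\quad\mbox{in $L_1$ and uniformly.}
\end{equation}

\emph{Step 3: if $\sigma\ge\sigma_2$, then $h(p_{F,\sigma},p_n)>\zeta/20$.} Suppose otherwise. Then $\sigma$ is bounded by a constant, because $p=p_{F,\sigma}$ gives mass at least $\frac12$ to a fixed ball. Let $w=F(B_\ell^c)$ and $p'=(1_{B_\ell}F)*\phi_\sigma$. Outside $B_{\ell/2}$, the density $p$ has mass at least $w/2$ and $p_n$ has mass $O(n^{-\infty})$. Thus $\sqrt{w/2}\le\zeta/20+O(n^{-\infty})$, and $g=\sqrt{p'}-\sqrt{p_n}$ satisfies $\|g\|_2\le\sqrt w+\zeta/20\le\zeta/8$.

Outside $B=B_{2\ell}$, the integrals of $|u|p'$, $|u|p_*$ and $u^2p_*$ are $O(n^{-\infty})$. On $B$, $|u|\le n^{1/10+o(1)}$. So \eqref{u} and \eqref{pn} give
$$\int_Bu(p'-p_n)\ge\zeta-O(1/n),\qquad\int_Bu^2p_n=1+o(1).$$
But $p'-p_n=2g\sqrt{p_n}+g^2$, and so
$$\int_Bu(p'-p_n)\le2\|g\|_2\Big(\int_Bu^2p_n\Big)^{1/2}+\|g\|_2^2\sup_B|u|\le\zeta/4+o(\zeta).$$
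This is a contradiction.

\emph{Step 4: the posterior.} We have $\zeta/20=m\epsilon_n$, and $\|p_n-p_*\|_1\le2\zeta$ by \eqref{pn}. By Step 3, the set $\scA_n=\{h(p,p_n)\le m\epsilon_n\}$ is contained in the set $\scA$ of case 2 of Proposition \ref{thin S}. Hence $\Pi(\scA_n)\le e^{-c_*n\epsilon_n^2}=e^{-4n\zeta^2}$.

Choose $E_n=B_{C\sqrt\ell}$ with $\int_{E_n^c}p_n\le n^{-3}$. On $E_n$ we have $p_*\ge n^{-C'}$, so $\int_{E_n}p_n^2/p_*\le1+\zeta^2+O(n^{-\infty})$. By Markov's inequality, with $p_n$-probability tending to one, all observations lie in $E_n$ and $\prod_i(p_*/p_n)(X_i)\ge e^{-2n\zeta^2}$. Since $G$ has a fixed number of atoms, case 1 of Proposition \ref{mass} gives
$$\Pi\{p\ge(1-1/n)p_*\mbox{ on }E_n\}\ge e^{-C\ell}.$$
As $\ell=o(n\zeta^2)$, we get $\int\prod_i(p/p_n)(X_i)\,d\Pi\ge e^{-3n\zeta^2}$ with probability tending to one. Therefore $\Psi_n(F_n)\le o(1)+e^{3n\zeta^2}\Pi(\scA_n)\to0$.
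\end{proof}

This proves the first claim in part 1 of Theorem \ref{lower}. For the second, note that $F_0\mapsto p_{F_0,\sigma_0}$ is continuous from the weak topology to the Hellinger metric. Since $\Psi_n$ is defined by closed balls, it is upper semicontinuous. So the sets $\mathcal U_i=\bigcup_{n\ge i}\{\Psi_n<2^{-i}\}$ are open. They are dense by Proposition \ref{trap}, because the measures $G$ there are dense and $m$ does not depend on $G$. The probability measures on $[-a,a]^d$ form a compact metrizable space, so $\bigcap_i\mathcal U_i$ is a dense $G_\delta$ by Baire's theorem. For $F_0$ in this set, $\Psi_n(F_0)$ is summable along a subsequence, and almost sure convergence along it follows. \qed

\appendix
\section{Appendix: Auxiliary results}

\begin{lemma}\label{deconv}
(i) Let $\psi$ be a real Schwartz function with integral one and $\hat\psi$ supported in $B_1$. For $\lambda\ge0$ let $\psi^\lambda$ have Fourier transform $e^{\lambda\|\xi\|^2/2}\hat\psi(\xi)$. Then $\int\psi^\lambda=1$, $\psi_s^\lambda*\phi_{s\sqrt\lambda}=\psi_s$, and $|\psi^\lambda(y)|\le C_Ke^\lambda(1+\|y\|)^{-K}$ for every $K$.

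(ii) Every $p_{F,\sigma}$ is within $L_1$ distance $Ce^{-\sigma^2\omega^2/16}$ of an $f\in L_1$ with $\hat f$ supported in $B_\omega$.
\end{lemma}

\begin{proof}
The identities in (i) are immediate from Fourier transforms. The bound holds because derivatives of $e^{\lambda\|\xi\|^2/2}\hat\psi$ of any fixed order are $O(e^\lambda)$ and vanish outside $B_1$.

For (ii), scale so that $\omega=1$. If $\sigma\le1$, take $f=0$. Otherwise let $\vartheta$ be smooth and even, equal to one on $B_{1/2}$ and zero outside $B_1$. The derivatives of $(1-\vartheta)\hat\phi_\sigma$ up to order $d+1$ have $L_1$ norm $O(e^{-\sigma^2/16})$. So its inverse transform is bounded by $Ce^{-\sigma^2/16}(1+\|x\|)^{-d-1}$. Now convolve with $F$.
\end{proof}

\begin{lemma}\label{renyi}
Let $p_0\in\scO_2$, $q=p_0*\phi_\sigma$ and $\delta=1/(d+1)$. Then $\int p_0(p_0/q)^\delta\le1+C\sigma^4$.
\end{lemma}

\begin{proof}
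The first two derivatives of $p_0$ vanish almost everywhere on $\{p_0=0\}$. So by \eqref{integr} the Hessians of $\sqrt{p_0+\epsilon}$ are bounded in $L_2$ as $\epsilon\downarrow0$, and $u=\sqrt{p_0}$ lies in the Sobolev space $H^2$.

We first recover the bound $h(p_0,q)\lesssim\sigma^2$ of \citet{gv07} and \citet{tokdar11}. With $\bar u=u*\phi_\sigma$ we have $\|\bar u-u\|_2\lesssim\sigma^2$. The Gaussian Poincar\'e and Cauchy--Schwarz inequalities give
$$0\le\sqrt q-\bar u\le\frac{q-\bar u^2}{\sqrt q}\le\sigma^2\,\frac{\|\nabla u\|^2*\phi_\sigma}{\sqrt q}\le\sigma^2\Big\{\frac{\|\nabla u\|^4}{u^2}*\phi_\sigma\Big\}^{1/2},$$
with $0/0=0$. The right side has $L_2$ norm $O(\sigma^2)$ by \eqref{integr}.

Next, $\int p_0(p_0/q)^\delta-1=\int q\,\Phi(p_0/q)$ with $\Phi(x)=x^{1+\delta}-1-(1+\delta)(x-1)$. For a fixed $K\ge1$, we have $\Phi(x)\lesssim(\sqrt x-1)^2$ if $x\le K$, and $\Phi(x)\le x^{1+\delta}$ otherwise. It remains to bound the integral of $p_0^{1+\delta}q^{-\delta}$ over $\{p_0>Kq\}$.

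Fix a cube of side $\sigma$, write $\langle\cdot\rangle$ for the average over it, and suppose $\mu^2=\langle u^2\rangle>0$. On the cube $q\gtrsim\mu^2$. Let $u-w$ be the $L_2$ projection of $u$ on affine functions over the cube. Then $|u-w|\lesssim\mu$ and $\langle w^2\rangle\le\mu^2$. So for a large constant $K$, $p_0>Kq$ implies $u\le2|w|$. By the H\"older and Sobolev--Poincar\'e inequalities,
$$\big\langle1\{p_0>Kq\}p_0^{1+\delta}q^{-\delta}\big\rangle\lesssim\mu^{-2\delta}\langle|w|^{2+2\delta}\rangle\le\langle|w|^{2/(1-\delta)}\rangle^{1-\delta}\lesssim\sigma^4\langle\|\nabla^2u\|^2\rangle.$$
Summing over a grid of cubes finishes the proof.
\end{proof}

\begin{lemma}\label{trig}
Fix $Y=\{y_1,\ldots,y_J\}\subset\real$, and let $k\to\infty$ with $k\le\ell$. Every real trigonometric polynomial $T$ of degree at most $k$ satisfies
$$\sum_{j=1}^JE\,T^2\big((y_j+\sqrt vZ)/\sqrt k\big)\ge\mu\sup T^2,$$
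where $\mu=e^{-Ck}$ if $J=1$ and $v\in(0,1]$ is fixed, and $\mu=\ell^{-76k}$ if $v=\ell^{-24J}$.
\end{lemma}

\begin{proof}
Let $K=\lceil(2k+1)/J\rceil$, so that $2k+1\le JK\le3k$. For $w\in[0,1]$ consider the nodes
$$\theta_{ji}=y_j/\sqrt k+(i+w)\sqrt v/K,\qquad1\le j\le J,\ 0\le i<K.$$
The function $e^{\ii k\theta}T(\theta)$ is a polynomial in $e^{\ii\theta}$ of degree below $JK$. Apply Lagrange interpolation at the points $e^{\ii\theta_{ji}}$. On the unit circle, the numerator of each basis polynomial is at most $2^{JK}$. In its denominator, the nodes with the same $j$ contribute at least
$$\{\sqrt v/(2K)\}^{K-1}\,i!\,(K-1-i)!\ge(c\sqrt v)^K.$$
If $J>1$, then $vk\to0$, and the other nodes contribute at least $(c/\sqrt k)^{(J-1)K}$. Hence
$$\sup T^2\le C^kv^{-K}k^{(J-1)K}\sum_{j,i}T^2(\theta_{ji}).$$
Integrate over $w$. The sum over $i$ becomes $K/\sqrt v$ times the integral of $T^2$ over $y_j/\sqrt k+[0,\sqrt v]$. On this interval the density of $(y_j+\sqrt vZ)/\sqrt k$ is at least $(2\pi v)^{-1/2}e^{-k/2}$. So we may take $\mu=C^{-k}v^Kk^{-(J-1)K}$, which gives the first case. In the second case this is at least $C^{-k}\ell^{-25JK}\ge\ell^{-76k}$ for large $n$.
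\end{proof}

\begin{lemma}\label{example}
Every class $\scH_{\beta,\tau}$ contains an exact density.
\end{lemma}

\begin{proof}
For $\tau<\infty$ let $w(x)=\exp\{-(1+\|x\|^2)^{\tau/2}\}$ and $L(x)=(1+\|x\|)^\tau$. For $\tau=\infty$ let $w(x)=\exp\{-1/(1-\|x\|^2)\}1\{\|x\|<1\}$ and $L(x)=(1-\|x\|^2)^{-2}$. In both cases $w$ is a Schwartz function and every power of $L$ is integrable against $w$. Also $|D^kw(x+y)|\le C_kw(x)L(x)^{|k|}$ when $w(x)>0$ and $\|y\|\le c/L(x)$.

Take $p_0\propto wW$, where $W(x)=1+\kappa\sum_{i\ge1}2^{-i\beta}\cos(2^ix_1)$ and $\kappa>0$ is so small that $\frac12\le W\le\frac32$. The tail bounds are clear. For $\|y\|\le1$, splitting the series at $2^i\|y\|=1$ gives
$$|\Delta_yW|\lesssim\|y\|^\nu,\qquad|\Delta_y^rW|\lesssim\|y\|^\beta,\qquad|\Delta_y^jW|\lesssim\|y\|^j\log(e/\|y\|)\quad(0\le j<r).$$
The product rule $\Delta_y^r(wW)(x)=\sum_j\binom rj\Delta_y^{r-j}w(x+jy)\,\Delta_y^jW(x)$ and its first-order version then give \eqref{holder} with $\Lambda=CL^{r/\beta}$.

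Since $\hat w$ decays faster than any power and $\hat w(0)>0$, we have $|\hat p_0(2^i,0,\ldots,0)|\asymp2^{-i\beta}$ for large $i$. If $\hat f$ is supported in $B_\omega$, choose $i$ with $\omega<2^i\le2\omega$. Then $\|p_0-f\|_1\ge|\hat p_0(2^i,0,\ldots,0)|\gtrsim\omega^{-\beta}$, which is \eqref{exact}.
\end{proof}

\end{document}
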